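\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sharp Sobolev exponents for the Monge--Amp\`ere equation]{Sharp Sobolev exponents for the Monge--Amp\`ere equation in the plane and for flat densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal Sobolev regularity of convex solutions of $\lambda\le\det D^2u\le\Lambda$ in the plane. The Hessian is locally in weak $L^p$ for $p=(\sqrt\Lambda+\sqrt\lambda)/(\sqrt\Lambda-\sqrt\lambda)$, and it need not be in $L^p$. In higher dimensions this exponent is still an upper bound, and it is asymptotically sharp for flat densities: as $\Lambda/\lambda\to1^+$, the optimal exponent for strictly convex solutions is asymptotic to $4/(\Lambda/\lambda-1)$ in every dimension. The planar proof passes through a superlevel set estimate of the form that Parissis and Rela used for flat Muckenhoupt weights. This estimate follows from an inequality for periodic adjoint solutions.
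\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Definitions and background}
Let $\Omega\subset\R^n$, $n\ge2$, be open and convex, and let $0<\lambda<\Lambda$. A convex function $u$ on $\Omega$ is an (Alexandrov) \emph{solution} of
\begin{equation}\label{eq.MA}
\lambda\le\det D^2u\le\Lambda
\end{equation}
if its Monge--Amp\`ere measure $E\mapsto|\partial u(E)|$ has a density $f$ with $\lambda\le f\le\Lambda$. No continuity of $f$ is assumed. This is the natural setting for optimal transport between densities bounded away from zero and infinity; see \cite{Fi,Gu}.

The regularity of solutions depends only on $n$ and on the ratio $K:=\Lambda/\lambda$. We set
\[
p_n(K):=\sup\{p\ge1:\ \text{every strictly convex solution of \eqref{eq.MA} is in }W^{2,p}_\loc\}.
\]
In the plane strict convexity is automatic \cite{Al}. In higher dimensions it has to be assumed, because of Pogorelov's singular solutions.

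Caffarelli \cite{C1} proved that $p_n(K)\to\infty$ as $K\to1^+$. In its usual form his argument raises the level of the Hessian by a fixed factor at each step, and gives a lower bound of order $\log\frac1{K-1}$. Wang \cite{Wa} constructed homogeneous solutions which show that $p_n(K)\to1$ as $K\to\infty$. For general $K$, De Philippis and Figalli \cite{DF} proved $W^{2,1}$ regularity. De Philippis, Figalli and Savin \cite{DFS}, and independently Schmidt \cite{Sc}, then obtained $p_n(K)>1$. These proofs use coverings by sections, which lose constants, and so they do not identify the exponent. To our knowledge $p_n(K)$ has not been determined for any $n\ge2$ and $K>1$.

The problem has a close relative in the theory of weights. The estimate of \cite{DF} bounds the integral of a maximal function of $\Delta u$ on a section, as in the Fujii--Wilson condition, and $\Delta u$ is an $A_\infty$ weight with respect to sections; see Maldonado \cite{Ma}. For a weight $w$ on the line with Fujii--Wilson constant $\delta$, Parissis and Rela \cite{PR} found the exact reverse H\"older exponent $\delta/(\delta-1)$, together with a weak-type estimate at the endpoint. Their idea is to replace $w$ by an auxiliary function $V$, in their case a local maximal function of $w$, which satisfies
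\begin{equation}\label{eq.super}
\int_{\{V>t\}}V\le\delta\,t\,|\{V>t\}|
\end{equation}
for large $t$, with no loss in the constant. This is the inequality that governs $A_1$ weights \cite{BSW,Ki}. In higher dimensions they dilate the stopping cubes until the stopping level is met exactly, and obtain an exponent of the right order for \emph{flat} weights, that is, as $\delta\to1^+$.

\subsection{Statement of the results}
We study the corresponding questions for \eqref{eq.MA}. Put
\[
p_*=p_*(K):=\frac{\sqrt K+1}{\sqrt K-1}=\frac{\sqrt\Lambda+\sqrt\lambda}{\sqrt\Lambda-\sqrt\lambda}.
\]
Our first result is an endpoint estimate in the plane.

\begin{theorem}\label{t.plane}
Let $u\in C(\overline{B_1})$ be a solution of \eqref{eq.MA} in the unit disc $B_1\subset\R^2$. Then
\[
\int_E\Delta u\le C\,|E|^{1-1/p_*}
\]
for all measurable $E\subset B_{1/2}$, where $C$ depends only on $\lambda$, $\Lambda$ and $\sup|u|$. In particular $D^2u\in L^{p_*,\infty}(B_{1/2})$, and $u\in W^{2,p}(B_{1/2})$ for every $p<p_*$.
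\end{theorem}

The weak-type space cannot be replaced by the strong one.

\begin{theorem}\label{t.example}
For all $n\ge2$ and $0<\lambda<\Lambda$ there is a strictly convex solution of \eqref{eq.MA} in $\R^n$ which does not belong to $W^{2,p_*}_\loc(\R^n)$.
\end{theorem}

Hence $p_2(K)=p_*(K)$ for every $K>1$. For instance, all planar solutions are in $W^{2,2}_\loc$ if and only if $\Lambda<9\lambda$.

In higher dimensions we determine the asymptotic behavior for flat densities. The limit does not depend on the dimension.

\begin{theorem}\label{t.flat}
For every $n\ge2$ we have $p_n(K)\le p_*(K)$ and
\[
\lim_{K\to1^+}(K-1)\,p_n(K)=4.
\]
Equivalently, $p_n(K)/p_*(K)\to1$ as $K\to1^+$.
\end{theorem}

We do not determine $p_n(K)$ for $n\ge3$ and fixed $K$.

The planar proof produces a function $V$ which satisfies \eqref{eq.super} with $\delta=(\sqrt K+1)/2$, and for this value $\delta/(\delta-1)=p_*$. Coverings are not precise enough to give this constant. We use instead Lemma~\ref{l.product}, which also yields the constant $4$ in Theorem~\ref{t.flat}.

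\begin{remark}
The partial Legendre transform is a classical tool. It reduces Theorem~\ref{t.plane} to the integrability of \emph{negative} powers of adjoint solutions of a linear equation in nondivergence form. Such solutions are $A_\infty$ weights by the work of Bauman \cite{Ba} and of Fabes and Stroock \cite{FS}. The sharp range of \emph{positive} powers in the plane was found by Astala, Iwaniec and Martin \cite{AIM}, using Astala's theorem \cite{As}. The latter controls negative powers of the norm of a quasiconformal gradient, whereas we need those of a single entry.

The number $1-1/p_*=2/(L+1)$, with $L=\sqrt K$, is also the exponent that Armstrong, Silvestre and Smart \cite{ASS} conjectured for the $W^{2,\varepsilon}$ estimate of supersolutions with ellipticity ratio $L$. See \cite{NT} for work on the planar case. We neither use nor prove that conjecture.

Lemma~\ref{l.product} is in the spirit of the quasiconvexity theorems of \v Sver\'ak \cite{Sv} and M\"uller \cite{Mu}. The example in Theorem~\ref{t.example} is a staircase laminate, a device due to Faraco \cite{Fa}; see also \cite{AFS}.
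\end{remark}

The paper has three further sections. In \S\ref{s.aux} we list the facts that we quote and prove two general lemmas. In \S\ref{s.plane} we prove Theorems~\ref{t.plane} and~\ref{t.example}. In \S\ref{s.higher} we prove Theorem~\ref{t.flat}.

\section{Auxiliary results}\label{s.aux}

\subsection{Notation and known facts}
Multiplying $u$ by a constant, we assume from now on that
\begin{equation}\label{eq.norm}
L^{-1}\le f\le L,\qquad L:=\sqrt K=:e^{\gamma}.
\end{equation}
Thus $p_*=(L+1)/(L-1)$. We write $B_\rho=B(0,\rho)$ and $t_+=\max(t,0)$. Subscripts on $u$ denote derivatives, and $\|\cdot\|$ is the operator norm of a matrix.

The following facts can be found in \cite{Fi,Gu}.
\begin{itemize}
\item[(M1)] Locally uniform limits of solutions are solutions. In a ball, the Dirichlet problem with bounded density $f\ge0$ and continuous boundary values has a unique convex solution. This solution depends continuously, in the uniform norm, on $f\in L^1$.
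\item[(M2)] In the plane every solution is strictly convex \cite{Al}. In any dimension, a strictly convex solution is $C^1$ \cite{C2}, belongs to $W^{2,1}_\loc$ \cite{DF}, and satisfies $\det D^2u=f$ a.e. It is smooth if $f$ is smooth \cite{C1}.
\item[(M3)] Let $\gamma\le1$, let $Z$ be convex with $B_\kappa\subset Z\subset B_{1/\kappa}$, and let $u$ be a solution in $Z$ with affine boundary values. Let $v$ solve $\det D^2v=1$ with the same boundary values. Then $|u-v|\le C\gamma$ in $Z$, and
\[
D^2v\ge C^{-1}I\ \text{ in }B_{\kappa/2},\qquad\|D^2v\|_{C^2(B_{\kappa/2})}\le C,
\]
where $C=C(n,\kappa)$. This is the comparison principle combined with Pogorelov's interior estimates.
\end{itemize}
Besides the Harnack inequality and the interior Schauder and $L^2$ estimates \cite{GT}, we need two linear facts. By a torus we mean $\T=\R^n/\ell\mathbb Z^n$ for some $\ell>0$.
\begin{itemize}
\item[(E1)] If $(a_{ij})$ is smooth and positive definite on $\T$, there is a smooth $\rho>0$ on $\T$ with $\sum_{i,j}\partial_{ij}(a_{ij}\rho)=0$. This is the density of the invariant measure; see \cite[Chapter 3]{BLP}.
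\item[(E2)] Let $\phi\in W^{2,1}(B_{2\rho})$ be bounded, and put $I=\|\Delta\phi\|_{L^1(B_{2\rho})}$.Then for $t>0$,
\[
\bigl|\{z\in B_\rho:\ \|D^2\phi(z)\|>t+C(\|\phi\|_\infty+I)\}\bigr|\le CI/t,
\]
where $C=C(n,\rho)$. Indeed, $\phi$ is a harmonic function plus the Newtonian potential of $\mathbf 1_{B_{2\rho}}\Delta\phi$, and the Calder\'on--Zygmund weak $(1,1)$ inequality applies to the latter.
\end{itemize}

\subsection{The superlevel lemma}
The next statement is an endpoint form of the main lemma of \cite{PR}, which goes back to \cite{BSW,Ki}.

\begin{lemma}\label{l.master}
Let $V\ge0$ be integrable on a measure space $(X,\nu)$ and let $\delta>1$. Suppose that
\[
\int_{\{V>t\}}V\,d\nu\le\delta\,t\,\nu(\{V>t\}),\qquad t\ge1.
\]
Then $\int(V-t)_+\,d\nu\le t^{-1/(\delta-1)}\int V\,d\nu$ for all $t\ge1$.
\end{lemma}

\begin{proof}
The function $G(t):=\int(V-t)_+\,d\nu=\int_t^\infty\nu(\{V>s\})\,ds$ is absolutely continuous. The hypothesis says that $G(t)\le-(\delta-1)\,t\,G'(t)$ for a.e.\ $t\ge1$. Hence $t^{1/(\delta-1)}G(t)$ is non-increasing on $[1,\infty)$.
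\end{proof}

\subsection{A substitute for the covering argument}
Write $\Delta':=\partial_2^2+\dots+\partial_n^2$. A pair $(a,b)$ of real functions in $L^2(\T)$ is \emph{admissible} if
\[
\partial_1^2b+\Delta'a=0
\]
in the sense of distributions. Admissible pairs form a vector space which contains all pairs of constants.

\begin{lemma}\label{l.product}
If $(a,b)$ is admissible and $\int_\T a\ge0$, then
\[
\int_{\{\min(a,b)<0\}}ab\le0.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq.sign}
\int_\T\alpha\beta\le0\quad\text{whenever $(\alpha,\beta)$ is admissible and }\int_\T\alpha=0.
\end{equation}
For each frequency $k=(k_1,k')$ we have $k_1^2\widehat\beta(k)+|k'|^2\widehat\alpha(k)=0$. If $k_1\ne0$, then $\widehat\beta(k)$ is a non-positive multiple of $\widehat\alpha(k)$. If $k_1=0$, then $\widehat\alpha(k)=0$. So \eqref{eq.sign} follows from Parseval's identity.

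The assertion of the lemma is equivalent to
\[
\int_\T ab\le\int_\T a_+b_+.
\]
Both sides are continuous on $L^2\times L^2$, and mollification preserves the hypotheses. We may therefore assume that $a$ and $b$ are smooth.

Let $P\ge a$ and $Q\ge b$ be smooth and strictly positive. By (E1), applied to the operator $Q\partial_1^2+P\Delta'$, there is a smooth $\rho>0$ such that $(P\rho,Q\rho)$ is admissible. Since $\int a\ge0$, we can multiply $\rho$ by a non-negative constant so that $\int P\rho=\int a$. By \eqref{eq.sign},
\[
0\ge\int_\T(a-P\rho)(b-Q\rho)\ge\int_\T\bigl(ab-2PQ\rho+PQ\rho^2\bigr)\ge\int_\T(ab-PQ).
\]
The middle inequality uses $\rho\ge0$, $a\le P$ and $b\le Q$. It remains to let $P\to a_+$ and $Q\to b_+$ uniformly.
\end{proof}

\section{Sharp estimates in two dimensions}\label{s.plane}

In this section $n=2$ unless stated otherwise. Given a smooth $f$ satisfying \eqref{eq.norm}, we call a smooth function $m>0$ an \emph{adjoint solution} if
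\[
\partial_1^2(fm)+\partial_2^2m=0.
\]
We write $m(F):=\int_Fm$.

\subsection{The periodic estimate}
We first treat the torus, where the superlevel inequality holds with no error term.

\begin{proposition}\label{p.periodic}
Let $m$ be an adjoint solution on a torus $\T$. Then for all measurable $F\subset\T$,
\[
\frac{|F|}{|\T|}\le6\Bigl(\frac{m(F)}{m(\T)}\Bigr)^{\frac2{L+1}}.
\]
\end{proposition}

\begin{proof}
Rescale so that $|\T|=m(\T)=1$. Put $\mu:=\min(m,fm)$ and note that $\max(m,fm)\le L\mu$. For $0<s\le1$ the pair $(m-s,fm-s)$ satisfies the hypotheses of Lemma~\ref{l.product}. On the set $\{\mu<s\}$ we have
\[
(m-s)(fm-s)=(s-\mu)\bigl(s-\max(m,fm)\bigr)\ge(s-\mu)(s-L\mu).
\]
Thus $\int(s-\mu)_+(s-L\mu)\le0$. With $t=1/s$ this reads
\begin{equation}\label{eq.level}
\int_\T(1-t\mu)_+^2\le(L-1)\,t\int_\T\mu\,(1-t\mu)_+,\qquad t\ge1.
\end{equation}

On $\T\times(0,1)$ define
\[
V(x,\tau):=\frac{\tau}{\mu(x)},\qquad d\nu:=\mu(x)\,dx\,d\tau.
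\]
Then $\int V\,d\nu=\frac12$, and
\[
\nu(\{V>t\})=\int_\T\mu\,(1-t\mu)_+,\qquad\int(V-t)_+\,d\nu=\frac12\int_\T(1-t\mu)_+^2.
\]
So \eqref{eq.level} is exactly the hypothesis of Lemma~\ref{l.master} with $\delta=(L+1)/2$. We conclude that
\[
\int_\T(1-t\mu)_+^2\le t^{-\frac2{L-1}},\qquad t\ge1.
\]
Considering the cases $t\mu\ge\frac12$ and $t\mu<\frac12$ gives $1\le2tm+4(1-t\mu)_+^2$. Integrating over $F$,
\[
|F|\le2t\,m(F)+4t^{-\frac2{L-1}}.
\]
If $|F|>0$, the choice $t=m(F)^{-(L-1)/(L+1)}\ge1$ completes the proof.
\end{proof}

\subsection{Localization}
To pass to a disc we use the fact that any two adjoint solutions are comparable in the interior. This is Bauman's Harnack inequality \cite{Ba}. We include a proof in order to show that the constant depends only on $L$.

\begin{lemma}\label{l.compare}
Let $m_1,m_2$ be adjoint solutions for the same $f$ in a neighborhood of $\overline{B_2}$. Then
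\[
\frac{m_1}{m_1(B_2)}\le C(L)\,\frac{m_2}{m_2(B_2)}\qquad\text{in }B_1.
\]
\end{lemma}

\begin{proof}
All implicit constants depend only on $L$. Let $\mathcal L:=f\partial_1^2+\partial_2^2$. Fix a non-zero $g\in C_c^\infty(B_1)$ with $g\ge0$, and let $\phi\in C^\infty(\overline{B_2})$ solve $\mathcal L\phi=-g$ in $B_2$ with $\phi=0$ on $\partial B_2$.

The function $\phi$ is positive in $B_2$, and $\mathcal L\phi=0$ for $1<|x|<2$. By Harnack's inequality there is $\kappa>0$ such that $\phi\approx\kappa$ on $\{|x|=3/2\}$. A computation gives $\mathcal L(|x|^{-L})\ge0$ and $\mathcal L(4-|x|^2)\le0$. Hence, by the maximum principle,
\[
\kappa\,(|x|^{-L}-2^{-L})\lesssim\phi\lesssim\kappa\,(4-|x|^2),\qquad\tfrac32\le|x|\le2.
\]
It follows that $-\partial_N\phi\approx\kappa$ on $\partial B_2$, where $N$ is the outer unit normal.

If $m$ is an adjoint solution and $\psi\in C^2(\overline{B_2})$ vanishes on $\partial B_2$, two integrations by parts give
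\[
\int_{B_2}m\,\mathcal L\psi=\int_{\partial B_2}m\,(fN_1^2+N_2^2)\,\partial_N\psi.
\]
Taking first $\psi=\phi$ and then $\psi=4-|x|^2$, we get
\[
\int gm\approx\kappa\int_{\partial B_2}m\approx\kappa\,m(B_2).
\]
The number $\kappa$ does not depend on $m$. Since $g$ is arbitrary, the lemma follows.
\end{proof}

\begin{corollary}\label{c.local}
Let $m$ be an adjoint solution in a neighborhood of the closure of $B(z,2\rho)$. Then for all measurable $F\subset B(z,\rho)$,
\[
|F|\le C(L)\,\rho^2\Bigl(\frac{m(F)}{m(B(z,2\rho))}\Bigr)^{\frac2{L+1}}.
\]
\end{corollary}

\begin{proof}
We may assume $z=0$ and $\rho=1$. Take a smooth cutoff $0\le\chi\le1$ which equals $1$ near $\overline{B_2}$ and is supported in $B_3$ and in the domain of $f$. Then $1+\chi(f-1)$ defines a smooth function on $\T=\R^2/6\mathbb Z^2$ which satisfies \eqref{eq.norm}. Let $m^\#$ be a corresponding adjoint solution on $\T$, given by (E1). By Lemma~\ref{l.compare},
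\[
\frac{m^\#(F)}{m^\#(\T)}\le\frac{m^\#(F)}{m^\#(B_2)}\le C(L)\,\frac{m(F)}{m(B_2)}.
\]
Now apply Proposition~\ref{p.periodic} to $m^\#$.
\end{proof}

\subsection{The weak-type estimate at the endpoint}

\begin{proof}[Proof of Theorem~\ref{t.plane}]
Let $\mathcal K$ be the set of all solutions in $B_1$ which are bounded by $\sup|u|+1$. By (M1) it is compact under locally uniform convergence. Its members are convex and $C^1$, so it is also compact in $C^1_\loc(B_1)$.

For $v\in\mathcal K$ let $P_v(x):=(v_1(x),x_2)$. By compactness and strict convexity there is $\rho\in(0,\frac1{100})$ such that
\[
\pm\bigl(v_1(x^0\pm\tfrac14e_1+te_2)-v_1(x^0)\bigr)>3\rho
\]
for all $v\in\mathcal K$, $x^0\in\overline{B_{1/2}}$ and $|t|\le3\rho$. By the intermediate value theorem, $P_v(B_1)$ contains $B(P_v(x^0),3\rho)$. By equicontinuity there is $r\in(0,\frac14)$, again independent of $v$ and $x^0$, such that
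\[
P_v(B(x^0,r))\subset B(P_v(x^0),\rho).
\]

Suppose that $v\in\mathcal K$ is smooth, with density $f$. Then $P_v$ is a diffeomorphism onto its image, with Jacobian $v_{11}$. Denote the new coordinates by $(\xi,y)$, and regard $X:=x_1$, $Y:=v_2$, $m:=1/v_{11}$ and $f$ as functions of $(\xi,y)$. The chain rule gives
\[
X_\xi=m,\qquad Y_\xi=\frac{v_{12}}{v_{11}}=-X_y,\qquad Y_y=v_{22}-\frac{v_{12}^2}{v_{11}}=fm.
\]
Therefore $(fm)_{\xi\xi}=Y_{\xi\xi y}=-X_{\xi yy}=-m_{yy}$, and $m$ is an adjoint solution.

For measurable $E\subset B(x^0,r)$ we have
\[
|P_v(E)|=\int_Ev_{11},\qquad m(P_v(E))=|E|.
\]
In particular $m(B(P_v(x^0),2\rho))\ge\pi r^2$. Corollary~\ref{c.local} now gives
\[
\int_Ev_{11}\le C(L)\,\rho^2\bigl(|E|/r^2\bigr)^{\frac2{L+1}}.
\]
Exchanging the two coordinates gives the same bound for $v_{22}$. Covering $B_{1/2}$ by finitely many discs of radius $r$, we obtain
\begin{equation}\label{eq.smooth}
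\int_E\Delta v\le C|E|^{\frac2{L+1}},\qquad E\subset B_{1/2},
\end{equation}
with the same $C$ for all smooth $v\in\mathcal K$.

Now approximate the density of $u$ in $L^1(B_1)$ by smooth densities satisfying \eqref{eq.norm}, and solve the Dirichlet problems with the boundary values of $u$. By (M1) and (M2), the solutions are smooth in $B_1$, converge uniformly to $u$, and eventually belong to $\mathcal K$. Their Laplacians are non-negative and converge weakly to $\Delta u$. Hence \eqref{eq.smooth} holds for $u$ when $E$ is open, and then for all measurable $E$ by outer regularity.

Since $2/(L+1)=1-1/p_*$, this is the stated inequality. Taking $E=\{x\in B_{1/2}:\Delta u(x)>t\}$ gives $|E|\le(C/t)^{p_*}$. Finally, $\|D^2u\|\le\Delta u$ by convexity.
\end{proof}

\subsection{Optimality of the exponent}
We use the following standard oscillation lemma.

\begin{lemma}\label{l.osc}
Let $U\subset\R^2$ be bounded, open and non-empty, let $i\in\{1,2\}$, and let $s,t>0$ and $0<\eta<1$. There are $\psi\in C_c^\infty(U)$ and an open set $U'\subset U$ such that:
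\begin{itemize}
\item[(i)] $\|\psi\|_{C^1}\le\eta$, and $D^2\psi$ is everywhere within distance $\eta$ of the segment $\{\tau\,e_i\otimes e_i:\ -s\le\tau\le t\}$;
\item[(ii)] $D^2\psi=t\,e_i\otimes e_i$ on $U'$, and $|U'|\ge(1-\eta)\bigl(1-\frac t{s+t}\bigr)|U|$.
\end{itemize}
\end{lemma}

\begin{proof}
By mollifying a step function of mean zero, we find a smooth $1$-periodic $h$ such that $-s\le h''\le t$, and $h''=t$ on an interval of length greater than $(1-\frac\eta2)\frac s{s+t}$. Choose $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ on an open set of measure greater than $(1-\frac\eta2)|U|$. Set $\psi(x):=N^{-2}\chi(x)h(Nx_i)$. Then
\[
D^2\psi=\chi(x)\,h''(Nx_i)\,e_i\otimes e_i+O(1/N),
\]
and the error term vanishes on any open set where $\chi=1$. Both properties hold for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.example}]
Let $n=2$, and let $\mathcal O$ be the open set of positive definite matrices with determinant in $(L^{-1},L)$. Put $A_j:=\diag(j,1/j)$ and $L_j:=L-1/j$. Fix a large $j_0$, so that in particular $L_j>1+1/j$ for $j\ge j_0$.

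For $j\ge j_0$ we construct smooth functions $u^{(j)}$ on $\R^2$ and decreasing open sets $U_j$ such that $D^2u^{(j)}\in\mathcal O$ everywhere and $D^2u^{(j)}=A_j$ on $U_j$. We start with the quadratic form of Hessian $A_{j_0}$ and with $U_{j_0}=B_1$. The passage from $j$ to $j+1$ has two steps.

First apply Lemma~\ref{l.osc} in $U_j$ with $i=1$, $t=1$ and $s=j-j/L_j$, and add $\psi$ to $u^{(j)}$. In $U_j$ the new Hessian is close to the segment from $\diag(j/L_j,1/j)$ to $\diag(j+1,1/j)$. It equals the second endpoint on $U'$.

Next apply Lemma~\ref{l.osc} in $U'$ with $i=2$, $t=\frac1j-\frac1{j+1}$ and $s=\frac{L_j}{j+1}-\frac1j$, and subtract the new $\psi$. In $U'$ the Hessian is now close to the segment from $A_{j+1}$ to $\diag(j+1,\frac{L_j}{j+1})$. It equals $A_{j+1}$ on an open set $U_{j+1}\subset U'$. This defines $u^{(j+1)}$.

Both segments are compact subsets of $\mathcal O$. So we can choose $\eta\le2^{-j}$ in each step in such a way that the Hessians remain in $\mathcal O$. The values of $t/(s+t)$ in the two steps are
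\[
\frac{L_j}{j(L_j-1)+L_j}\qquad\text{and}\qquad\frac1{j(L_j-1)}.
\]
Their sum is $p_*/j+O(j^{-2})$. Hence $|U_{j+1}|\ge(1-p_*/j-Cj^{-2})|U_j|$, and therefore
\[
|U_j|\ge c\,j^{-p_*},\qquad j\ge j_0,
\]
for some $c>0$.

The functions $u^{(j)}$ converge in $C^1$ to a function $u$. By (M1) and (M2), $u$ is a strictly convex solution. Moreover, $\nabla u=\nabla u^{(j)}$ outside $U_j$.

Suppose that $u\in W^{2,p_*}_\loc$. Then $\partial_1(u-u^{(j)})$ is a compactly supported Sobolev function which vanishes outside $U_j$. Its derivative has integral zero and vanishes a.e.\ outside $U_j$. Thus $\int_{U_j}u_{11}=j|U_j|$. This implies $|U_j|\to0$, while by Jensen's inequality
\[
\int_{U_j}u_{11}^{p_*}\ge j^{p_*}|U_j|\ge c.
\]
This contradicts the integrability of $u_{11}^{p_*}$ on $B_1$.

For $n\ge3$ take $u(x_1,x_2)+\frac12(x_3^2+\dots+x_n^2)$.
\end{proof}

\section{Asymptotically sharp estimates in higher dimensions}\label{s.higher}

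The upper bound in Theorem~\ref{t.flat} is Theorem~\ref{t.example}. Since $2\gamma=\log K$ and $(K-1)p_*=(\sqrt K+1)^2$, it remains to prove
\begin{equation}\label{eq.goal}
\liminf_{\gamma\to0^+}\ \gamma\,p_n(e^{2\gamma})\ge2.
\end{equation}
We raise the level of the Hessian in steps of relative size $A\gamma$. Each step is controlled by the linearized equation. Taking $A$ large makes the constants lost in the covering argument negligible.

\subsection{The linearized problem}
The following exponential estimate is also a consequence of Burkholder's inequalities \cite{Bu} and the martingale representation of second order Riesz transforms \cite{BM}. We derive it from Lemma~\ref{l.product}.

\begin{lemma}\label{l.exp}
If $\psi\in W^{2,2}(\T)$ and $|\Delta\psi|\le\gamma$, then
\[
|\{\partial_1^2\psi>(s+1)\gamma\}|\le e^{-2s}|\T|,\qquad s\ge0.
\]
\end{lemma}

\begin{proof}
Put $h:=\max(\partial_1^2\psi,-\Delta'\psi)$. The minimum of the same two functions is $h-|\Delta\psi|\ge h-\gamma$. For $t\ge0$, Lemma~\ref{l.product} applies to the pair $(t-\partial_1^2\psi,\ t+\Delta'\psi)$ and gives $\int(h-t)_+(h-t-\gamma)\le0$. Thus
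\[
\Psi(t):=\fint_\T(h-t)_+^2\le\gamma\fint_\T(h-t)_+=-\frac\gamma2\Psi'(t).
\]
By the Cauchy--Schwarz inequality this implies $\Psi(0)\le\gamma^2$. Hence $\Psi(s\gamma)\le\gamma^2e^{-2s}$, and Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Flat solutions and their sections}
From now on all solutions are strictly convex and satisfy \eqref{eq.norm}. Let $q(z):=|z|^2/2$. A \emph{rescaling} of $u$ at $(x,r)$ is a function
\[
\tilde u(z)=r^{-2}u(x+rTz)-\ell(z),\qquad\det T=1,\quad\ell\text{ affine}.
\]
It is again a solution. We say that $u$ is \emph{$\sigma$-flat at $(x,r)$} if some rescaling at $(x,r)$ is defined near $\overline{B_{100}}$ and satisfies $|\tilde u-q|\le\sigma$ on $\overline{B_{100}}$.

For $M\ge1$, let $\F(M)$ be the class of solutions defined near $\overline{B_{100}}$ with $|u-q|\le M\gamma$ on $\overline{B_{100}}$. \emph{Every statement about $\F(M)$ is made for $\gamma$ sufficiently small in terms of $n$ and $M$.}

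The sections of $u$ are the convex sets
\[
S(x,r):=\{y:\ u(y)<u(x)+\nabla u(x)\cdot(y-x)+r^2/2\}.
\]
The sections $\tilde S$ of a rescaling satisfy $S(x+rTz,\rho r)=x+rT\tilde S(z,\rho)$.

Suppose that $|u-q|\le\sigma$ on $B_{100}$, where $\sigma$ is below a small absolute constant. Comparing with difference quotients of step $2\sqrt\sigma$, convexity gives $|\nabla u(x)-x|\le2\sqrt\sigma$ for $|x|\le50$. Consequently
\begin{equation}\label{eq.round}
B(x,0.9\rho)\subset S(x,\rho)\subset B(x,1.1\rho),\qquad|x|\le50,\quad\tfrac14\le\rho\le10.
\end{equation}

The next lemma is Caffarelli's iteration \cite{C1}, with the linear dependence on $\gamma$ made explicit.

\begin{lemma}\label{l.flat}
There is a dimensional constant $M_n\ge1$ with the following properties, for small $\gamma$.
\begin{itemize}
\item[(i)] Every solution has, at each point of its domain, a rescaling in $\F(M_n)$.
\item[(ii)] If $u\in\F(M)$, $|x|\le50$ and $0<r\le\frac12$, then $u$ has a rescaling at $(x,r)$ in $\F(M_nM)$.
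\end{itemize}
\end{lemma}

\begin{proof}
All constants in this proof are dimensional. Suppose that $u$ and $v$ are as in (M3), with a dimensional $\kappa$, and put $H:=\sup_{B_{\kappa/4}}|D^3v|$. Take $T:=D^2v(0)^{-1/2}$, so that $\det T=1$ and $\|T\|\le C$. Taylor's formula shows that, for all $\theta\le c$,
\begin{equation}\label{eq.taylor}
u\ \text{ is }\ (CH\theta+C\gamma\theta^{-2})\text{-flat at }(0,\theta).
\end{equation}

Assume that $|u-q|\le\sigma\le\sigma_*$ on $B_{100}$, where $\sigma_*$ is so small that \eqref{eq.round} holds. Apply (M3) in $Z=S(0,10)$. In $B_{\kappa/2}$ the function $v-q$ is bounded by $\sigma+C\gamma$. It solves the linear equation with coefficient matrix $\int_0^1\operatorname{cof}((1-t)I+tD^2v)\,dt$, which is uniformly elliptic and bounded in $C^2$. By the Schauder estimates, $H\le C(\sigma+\gamma)$. Fixing a small dimensional $\theta$ in \eqref{eq.taylor} and using affine invariance, we obtain
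\begin{equation}\label{eq.improve}
\sigma\text{-flat at }(x,r),\ \ \sigma\le\sigma_*\quad\Longrightarrow\quad\bigl(\tfrac\sigma2+C_0\gamma\bigr)\text{-flat at }(x,\theta r).
\end{equation}
If $2C_0\gamma\le\sigma_*$, this can be iterated. It shows that $u$ is $(2^{-k}\sigma+2C_0\gamma)$-flat at $(x,\theta^kr)$ for all $k\ge0$.

For (ii), note that $u$ is $4M\gamma$-flat at $(x,\frac12)$. So it is $(4M+2C_0)\gamma$-flat at each $(x,\theta^k/2)$. Passing to an intermediate radius costs at most a factor $\theta^{-2}$.

For (i), fix $x$. By strict convexity, some section centered at $x$ is compactly contained in the domain. By John's lemma and Alexandrov's maximum principle \cite{Fi,Gu}, a rescaling at $x$ maps it to a set $Z$ with $B_\kappa\subset Z\subset B_{1/\kappa}$, for a dimensional $\kappa$. Then \eqref{eq.taylor} holds with $H\le C$. Choosing first the radius and then $\gamma$ small, we find that $u$ is $\sigma_*$-flat at some $(x,r)$. Now iterate \eqref{eq.improve} until $2^{-k}\sigma_*\le\gamma$.
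\end{proof}

We record the covering properties of sections in the form that we need; compare \cite{CG}.

\begin{lemma}\label{l.cover}
Let $u\in\F(M)$, let $x,x'\in B_{50}$, and let $r,r'\in(0,\frac12]$.
\begin{itemize}
\item[(i)] $|S(x,r)|\ge|B_{0.9}|r^n$, $|S(x,8r)|\le|B_{10}|r^n$, and $S(x,r)\subset B(x,3\sqrt r)$.
\item[(ii)] If $r'\le2r$ and $S(x',r')$ meets $S(x,r)$, then $S(x',r')\subset S(x,8r)$.
\end{itemize}
Consequently, every family of such sections has a disjoint subfamily $\{S(x_i,r_i)\}$ for which the sets $S(x_i,8r_i)$ cover the union of the family. Also, the Lebesgue density theorem holds for sections at almost every point of $B_{50}$.
\end{lemma}

\begin{proof}
We apply \eqref{eq.round} to the rescalings given by Lemma~\ref{l.flat}(ii). This yields the volume bounds and the inclusion $S(x,r/4)-x\subset\frac12(S(x,r)-x)$. Iterating the latter, starting from $S(x,\frac12)\subset B(x,1)$, gives the last claim in (i).

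For (ii), let $y$ be a common point. Rescaling at $(x',r')$ shows that $S(x',r')\subset S(y,\frac52r')\subset S(y,5r)$. Rescaling at $(x,r)$ shows that $S(y,5r)\subset S(x,8r)$.

Vitali's selection argument now gives the covering statement, and hence the weak $(1,1)$ inequality for the associated maximal operator. Since sections shrink to their centers, the density theorem follows.
\end{proof}

\subsection{The superlevel estimate}
We begin with a crude bound which is linear in $\gamma$.

\begin{lemma}\label{l.weak}
If $u\in\F(M)$ and $A\ge1$, then
\[
|\{z\in B_{45}:\ \|D^2u(z)-I\|>A\gamma\}|\le C(n)M/A.
\]
\end{lemma}

\begin{proof}
Let $\phi:=u-q$. Applying $t-1\ge\log t$ to the eigenvalues of $D^2u$ gives
\begin{equation}\label{eq.subh}
\Delta\phi\ge\log f\ge-\gamma\qquad\text{a.e.}
\end{equation}
Test the non-negative function $\Delta\phi+\gamma$ against a cutoff in $C_c^\infty(B_{100})$ which equals $1$ on $B_{90}$, and integrate by parts. This gives $\|\Delta\phi\|_{L^1(B_{90})}\le CM\gamma$. The lemma follows from (E2).
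\end{proof}

The next lemma turns a bound at one level into a bound at all levels. As in \cite{PR}, the stopping sets are dilated continuously until the stopping condition holds with equality. We stop according to the density of a level set, as in the treatment of the Gurov--Reshetnyak condition in \cite{KLS}.

\begin{lemma}\label{l.iterate}
Let $M\ge1$ and $M':=M_nM$. There is $A_0=A_0(n,M)$ with the following property. Suppose that $A\ge1$ and $0<\vartheta\le\frac12$ satisfy
\begin{equation}\label{eq.onestep}
|\{z\in B_{10}:\ v_{\omega\omega}(z)>e^{A\gamma}\}|\le\tfrac\vartheta2|B_{0.9}|
\end{equation}
for all $v\in\F(M')$ and all unit vectors $\omega$. Then for all $u\in\F(M)$, all unit vectors $\omega$, and all integers $k\ge0$,
\[
|\{z\in B_{30}:\ u_{\omega\omega}(z)>e^{(k+1)(A+A_0)\gamma}\}|\le\vartheta^k.
\]
\end{lemma}

\begin{proof}
Fix a dimensional $\eta\in(0,1)$ so small that $\eta<\frac12|B_{0.45}|$ and
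\[
\sum_{k\ge0}d_k\le15,\qquad\text{where}\quad d_k:=3\bigl(2^{1-k}\eta/|B_{0.9}|\bigr)^{\frac1{2n}}.
\]
By Lemma~\ref{l.weak} there is $A_0=A_0(n,M)$ such that
\begin{equation}\label{eq.A0}
|\{z\in B_{45}:\ |\log v_{\omega\omega}(z)|>A_0\gamma\}|\le\eta
\end{equation}
for all $v\in\F(M')$ and all unit vectors $\omega$.

Put $w:=u_{\omega\omega}$, $t_k:=e^{(k+1)(A+A_0)\gamma}$, $\rho_0:=45$ and $\rho_{k+1}:=\rho_k-d_k$. Define
\[
E_k:=\{z\in B_{\rho_k}:\ w(z)>t_k\}.
\]
Since $\rho_k\ge30$, it suffices to prove $|E_k|\le\eta\vartheta^k$. For $k=0$ this follows from \eqref{eq.A0}. Assume that it holds for some $k$.

Let $x\in E_{k+1}\subset E_k$ be a density point of $E_k$ with respect to sections. The ratio $|E_k\cap S(x,r)|/|S(x,r)|$ is continuous in $r$ and tends to $1$ as $r\to0$. At $r=\frac12$ it is less than $\frac12$, by \eqref{eq.round} and the choice of $\eta$. So there is $r=r_x\in(0,\frac12)$ such that
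\begin{equation}\label{eq.half}
|E_k\cap S(x,r)|=\tfrac12|S(x,r)|.
\end{equation}
By Lemma~\ref{l.cover}(i), $\frac12|B_{0.9}|r^n\le|E_k|\le2^{-k}\eta$, and hence $S(x,r)\subset B(x,d_k)\subset B_{\rho_k}$. Thus $w\le t_k$ on half of $S(x,r)$.

Let $v\in\F(M')$ be a rescaling of $u$ at $(x,r)$, with matrix $T$. Then
\[
w(x+rTz)=w_0\,v_{\omega'\omega'}(z),\qquad w_0:=|T^{-1}\omega|^2,\quad\omega':=\frac{T^{-1}\omega}{|T^{-1}\omega|}.
\]
In the $z$ variable, half of $S(x,r)$ is a subset of $B_{1.1}$ of measure at least $\frac12|B_{0.9}|>\eta$. By \eqref{eq.A0} there is a point at which both $w\le t_k$ and $v_{\omega'\omega'}\ge e^{-A_0\gamma}$. Therefore $w_0\le t_ke^{A_0\gamma}$, and $w>t_{k+1}$ implies $v_{\omega'\omega'}>e^{A\gamma}$.

The section $S(x,8r)$ corresponds to a subset of $B_{10}$. So \eqref{eq.onestep} and \eqref{eq.half} give
\[
|E_{k+1}\cap S(x,8r)|\le\tfrac\vartheta2|B_{0.9}|r^n\le\vartheta\,|E_k\cap S(x,r)|.
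\]
Summing over the disjoint subfamily provided by Lemma~\ref{l.cover}, we get $|E_{k+1}|\le\vartheta|E_k|$.
\end{proof}

A first application of Lemma~\ref{l.iterate} shows that the error made in linearizing the equation is of second order.

\begin{lemma}\label{l.quadratic}
If $u\in\F(M)$ and $\phi:=u-q$, then
\[
\|\Delta\phi-\log f\|_{L^1(B_{20})}\le C(n,M)\,\gamma^2.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l.weak}, condition \eqref{eq.onestep} holds with $\vartheta=\frac12$ and some $A=A(n,M)$. With $A_1:=A+A_0$, Lemma~\ref{l.iterate} gives, for small $\gamma$,
\[
\int_{B_{30}}(u_{\omega\omega}-1)_+^2\le|B_{30}|\bigl(e^{A_1\gamma}-1\bigr)^2+\sum_{k\ge0}2^{-k}\bigl(e^{(k+2)A_1\gamma}-1\bigr)^2\le C\gamma^2.
\]
Summing over the coordinate directions and using \eqref{eq.subh}, we get $\|\Delta\phi\|_{L^2(B_{30})}\le C\gamma$. The interior $L^2$ estimate then shows that $X:=D^2\phi$ satisfies $\|X\|_{L^2(B_{20})}\le C\gamma$.

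It remains to observe that
\[
0\le\Delta\phi-\log f=\tr X-\log\det(I+X)\le C\|X\|^2.
\]
For $\|X\|\le\frac12$ the last inequality is Taylor's formula. For $\|X\|>\frac12$ it follows from $\log f\ge-1$.
\end{proof}

\subsection{The proof of Theorem~\ref{t.flat}}
We prove \eqref{eq.goal}. Take $M=M_n$ and $M'=M_n^2$. The constants $C,C_1,C_2$ below are dimensional, and so is $A_0$.

Fix $s>0$ and let $v\in\F(M')$, with density $f$. Put $\phi:=v-q$. On $\T=\R^n/100\,\mathbb Z^n$ define $g$ as follows: $g:=\log f$ on $B_{20}$, $g(z):=-\log f(z-50e_1)$ on $B_{20}+50e_1$, and $g:=0$ elsewhere. Then $|g|\le\gamma$ and $\int_\T g=0$. Let $\psi$ be the periodic solution of $\Delta\psi=g$ with mean zero. It satisfies $\|\psi\|_\infty\le C\gamma$.

By Lemma~\ref{l.quadratic}, $\|\Delta(\phi-\psi)\|_{L^1(B_{20})}\le C\gamma^2$. So (E2), with $t=\gamma$, shows that
\[
\|D^2(\phi-\psi)\|\le C_1\gamma
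\]
in $B_{10}$, outside a set of measure at most $C\gamma$. Together with Lemma~\ref{l.exp} this gives
\[
|\{z\in B_{10}:\ v_{11}(z)>1+(s+1+C_1)\gamma\}|\le100^ne^{-2s}+C\gamma.
\]
The class $\F(M')$ is invariant under rotations, so the same bound holds in every direction. Suppose that $s$ is large and that $\gamma$ is small in terms of $n$ and $s$. Then \eqref{eq.onestep} holds with
\[
A=s+1+C_1,\qquad\vartheta=C_2e^{-2s}\le\tfrac12.
\]
By Lemma~\ref{l.iterate}, every $u\in\F(M_n)$ has $D^2u\in L^p(B_{30})$ provided that $\vartheta\,e^{p(A+A_0)\gamma}<1$, that is, provided that
\[
\gamma p<\frac{2s-\log C_2}{s+1+C_1+A_0}.
\]
By Lemma~\ref{l.flat}(i), every strictly convex solution belongs to $W^{2,p}_\loc$ for the same $p$. Hence
\[
\liminf_{\gamma\to0^+}\ \gamma\,p_n(e^{2\gamma})\ge\frac{2s-\log C_2}{s+1+C_1+A_0}.
\]
Letting $s\to\infty$ proves \eqref{eq.goal}, and with it Theorem~\ref{t.flat}. \qed

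\end{document}
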